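# Vinogradov's double shift at polynomial length: sums of distinct powers and zeros of Littlewood polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T(k)$ be the largest integer that is not a sum of distinct $k$th powers. We determine $\log T(k)$ up to a constant factor and prove that $T(k)>T(k+1)$ infinitely often, answering a question of Erdős and Graham. The same method shows that the largest multiplicity of a zero at $1$ of a $\pm1$ polynomial of degree at most $x$ is asymptotic to $\log^2x/\log\log x$. It also gives an asymptotic formula for the least degree of a $0,1$ polynomial with an $m$-fold zero at $-1$.

## 1. Results

Throughout, $p$ denotes a prime, and implied constants are absolute.

### Sums of distinct powers

For $k\ge2$, let $T(k)$ be the largest integer that is not a sum of distinct positive $k$th powers. It exists by a theorem of Sprague. Erdős and Graham [EG] asked whether $T(k)>T(k+1)$ for infinitely many $k$. This is Problem 345 in Bloom's list of Erdős problems. The best general upper bound I know is Kim's $\log T(k)\ll k^4$ [K].

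Put $\beta(u)=\prod_{p-1\mid u}p$. For even $u$ this is the denominator of the Bernoulli number $B_u$.

**Theorem 1.** For all $k\ge 2$,
$$
\max\Big\{\log k,\ \max_{1\le j<k}\frac{\log\beta(k-j)}{j+1}\Big\}-O(1)\le \frac{\log T(k)}k\le \max_{1\le j<k}\frac{\log\beta(k-j)}{j+1/2}+O(\log k).
$$
Consequently:

1. $T(k+1)<T(k)^{0.81}$ for infinitely many $k$.
2. For $B$ large, $T(k)\le x^{Bk}$ for all but $O(x/B)$ integers $k\le x$.
3. $\log T(k)=k^{1+o(1)}$, but $\log T(k)/(k\log k)$ is unbounded.

### Littlewood polynomials

Let $m^*(n)$ be the largest multiplicity of the zero at $1$ of a polynomial $\sum_{x=0}^{n-1}\pm z^x$. Thus $m^*(n)\ge m$ means that $\{0,\dots,n-1\}$ splits into two sets with equal sums of $j$th powers for $0\le j<m$. Let $N^*(m)$ be the least such $n$.

Prouhet's construction gives $N^*(m)\le2^m$, and Byrnes asked whether this is optimal. Boyd [Bo] showed that it is not, and proved $N^*(m)\ge e^{(1+o(1))\sqrt m}$. His argument gives $m^*(n)\ll\log^2n/\log\log n$. Freiman and Litsyn [FL] treated fixed $m$ and large $n$. The upper bounds for $N^*(m)$ that I know are all exponential, such as $N^*(m)\ll192^{m/9}$, obtained by multiplying small examples [BG, BGPW]. They produce multiplicities only of order $\log n$.

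For even $n$, put
$$
\kappa(n)=\min\Big\{\frac{\varphi(p^a)}{\log p}: p\text{ odd},\ p^a\nmid n\Big\},\qquad \mu(n)=\min\{2^{v_2(n)}-1,\ \kappa(n)\log n\}.
$$

**Theorem 2.** For even $n\ge4$,
$$
\Big(1-O\Big(\frac{\log\log n}{\log n}\Big)\Big)\mu(n)\le m^*(n)\le\mu(n).
$$
In particular,
$$
\max_{n\le x}m^*(n)\sim\frac{\log^2x}{\log\log x},\qquad \log N^*(m)\sim\sqrt{\tfrac12m\log m},\qquad m^*(2^a)\sim\frac{\log4}{\log3}\,a .
$$

The upper bound follows from Boyd's arguments. The lower bound is new.

### Newman polynomials

Let $\nu(m)$ be the least degree of a nonzero polynomial with coefficients $0,1$ that is divisible by $(z+1)^m$. Borwein and Mossinghoff [BM] proved $2^m+c_1m\le\nu(m)\le\frac{103}{96}2^m+c_2$.

**Theorem 3.** For large $m$, we have $2^m+2^{m/2}-3\le\nu(m)\le2^m+m^{O(1)}2^{m/2}$.

### Method

Our argument resembles Ford's form of Vinogradov's method [F, Lemma 5.1]. Ford shifts the variable by a product $ab$ and treats the two factors differently. The complete Vinogradov system is spent on $a$ alone. Only an incomplete system is imposed on $b$, which runs over a set of integers without small prime factors, chosen to control the dependence on the degree.

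We use a similar division of labour for sums whose length is only a power of the degree. Ford's mean value estimates are trivial in that range. We take a single solution of the complete system in $a$ and dilate it by all large primes $b$ (Proposition 6). Theorem 1 concerns the most incomplete system, a single equation of degree $k$, and a second use of dilations isolates that equation (Proposition 8).

The pigeonhole step is classical (compare [BV]). The Fourier argument in Proposition 7 follows the scheme of Kuperberg, Lovett and Peled [KLP]. The rounding in Proposition 9 is a form of Babai's nearest-plane method.

## 2. Notation and two lemmas

Write $\mathrm e(t)=e^{2\pi it}$, and let $\|t\|$ be the distance from $t$ to $\mathbb Z$. Put
$$
I=\{0,\dots,n-1\},\qquad U=\sum_{x\in I}z^x,\qquad Z_s=\prod_{u=1}^s(z^u-1),\qquad F^{[j]}=F^{(j)}/j!.
$$
A polynomial $F=\sum f_az^a$ acts on sequences by $(F\theta)(x)=\sum f_a\theta(x+a)$. Set $\langle F,\theta\rangle=(F\theta)(0)$. We say that $F$ *kills* $\theta$ if $F\theta$ vanishes wherever it is defined. For real sequences, put $\|\vartheta\|_1=\sum_{x\in I}|\vartheta(x)|$.

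A *cyclotomic product* is a product of cyclotomic polynomials $\Phi_q$. A real sequence on $I$ killed by a cyclotomic product $E$ of degree at most $n$ extends uniquely to a sequence on $\mathbb Z$ killed by $E$. It has a unique expression
$$
\vartheta(x)=\sum_\zeta g_\zeta(x)\zeta^x,\qquad g_\zeta(x)=\sum_jc_{\zeta,j}x^j, \tag{1}
$$
where $\deg g_\zeta$ is less than the multiplicity of $\zeta$ in $E$.

For $0\ne F\in\mathbb Z[z]$, let $e=e_q(F)$ be the multiplicity of $\Phi_q$ in $F$, and put
$$
h_q(F)=\prod_{\zeta\text{ of order }q}|F^{[e]}(\zeta)|^{1/\varphi(q)}.
$$
Then $h_q(FG)=h_q(F)h_q(G)$ and $h_q(F)\ge1$. For a nonzero ideal $\mathfrak a$ of $\mathbb Z[\zeta_q]$, put $h(\mathfrak a)=(\operatorname{Norm}\mathfrak a)^{1/\varphi(q)}$.

**Lemma 4.**

(a) If $q\mid s$, then $h_q(Z_s)\le s^{2s/q}$.

(b) $h_q(\Phi_q)\le q$. For $r\ne q$, we have $h_q(\Phi_r)=p^{\varphi(\min(q,r))/\varphi(q)}$ if $q/r$ is a positive or negative power of a prime $p$, and $h_q(\Phi_r)=1$ otherwise.

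(c) Every nonzero ideal $\mathfrak a$ contains a nonzero element all of whose conjugates have modulus at most $\sqrt q\,h(\mathfrak a)$.

*Proof.* For $\zeta$ of order $q$ we have $\prod_{0<u<q}|\zeta^u-1|=q$. Hence $h_q(Z_s)=q^{2s/q}(s/q)!$, which gives (a). Part (b) consists of the bound $|\operatorname{disc}\Phi_q|\le q^{\varphi(q)}$ and the formula for cyclotomic resultants [A]. Part (c) is Minkowski's theorem with the same discriminant bound. ∎

**Lemma 5.** Let $M\ge320$, $n\ge M^8$, $E\mid Z_M$ and $\deg E\le M$. If $E$ kills $\vartheta$, then in (1)
$$
\max_{[0,n]}|g_\zeta^{(j)}|\le64M^2\Big(\frac{2M^2}n\Big)^j\frac{\|\vartheta\|_1}n .
$$

*Proof.* Let $H=\max_\zeta\max_{[0,n]}|g_\zeta|$, attained at $\zeta=\omega$. Markov's inequality gives $|g_\zeta^{(j)}|\le(2M^2/n)^jH$ on $[0,n]$. So $|g_\omega|\ge H/2$ on an interval of length $n/(4M^2)$, and $\sum_I|g_\omega|^2\ge nH^2/(32M^2)$.

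Distinct roots of $E$ are at least $4/M^2$ apart. For $\zeta\neq\omega$, partial summation therefore gives
$$
\Big|\sum_{x\in I}g_\zeta(x)\overline{g_\omega(x)}(\zeta/\omega)^x\Big|\le5M^4H^2.
$$
Pairing $\vartheta$ with $\overline{g_\omega(x)\omega^x}$, we obtain
$$
H\|\vartheta\|_1\ge \frac{nH^2}{32M^2}-5M^5H^2\ge \frac{nH^2}{64M^2}.\qquad∎
$$

## 3. The double shift

Given a cyclotomic product $D$ of degree $d\ge1$ and an integer $n\ge3$, we always write
$$
A=100d^4,\qquad M=A^3,\qquad \Lambda=M\log n .
$$

**Proposition 6.** Suppose $n\ge M^8$. There is a cyclotomic product $E$, with $D\mid E\mid Z_M$ and $\deg E\le M$, having the following property. Let $\theta:I\to\mathbb R/\mathbb Z$ be killed by $E$, and suppose that
$$
\varepsilon:=M\Big(\frac{\log n}n\sum_{x\in I}\|\theta(x)\|^2\Big)^{1/2}<\frac1M .
$$
Then $\theta$ lifts to a real sequence $\vartheta:I\to[-\varepsilon,\varepsilon]$ killed by $E$.

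*Proof.* **The variable $a$.** To a set $S\subseteq\{0,\dots,A-1\}$ attach the power sums
$$
\sum_{a\in S,\ a\equiv c\ (q)}a^j\qquad(q\ge1,\ \ c\bmod q,\ \ 0\le j<e_q(D)).
$$
Since $q\le2\varphi(q)^2$, there are at most $2d^2$ sums, and each lies in $[0,A^d]$. As $2^A>(A^d+1)^{2d^2}$, two sets have the same sums. Subtract their generating polynomials and remove a power of $z$. This gives a polynomial $R$ with coefficients $0,\pm1$ and degree $r<A$, such that $R(0)\ne0$ and $D\mid R$.

**The variable $b$.** Let $\mathcal B$ be the set of primes in $(A,n/(2A)]$. The bound $\pi(y)\ge y/\log y$, valid for $y\ge17$, shows that $|\mathcal B|\ge n/(4A\log n)$ and that $\mathcal B$ has at least $A$ elements below $A^2$. Put $R_b(z)=R(z^b)$, and let $E$ be the monic greatest common divisor of the $R_b$ for $b\in\mathcal B$. Each $b$ is coprime to the orders of the roots of $D$, so $D\mid E$.

If $E(w)=0$, then $w\neq0$ and every $w^b$ is a root of $R$. Hence $w^b=w^{b'}$ for two distinct $b,b'<A^2$. So $w$ is a root of unity of order less than $A^2$, and its multiplicity is at most $r<A$. Thus $E\mid Z_M$. Also $\deg E\le rb_1\le M$, where $b_1=\min\mathcal B$.

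**Lifting.** Every $R_b$ kills $\theta$, and the extreme coefficients of $R$ are $\pm1$. Therefore
$$
\|\theta(x)\|\le\sum_{a=1}^r\|\theta(x\pm ab)\|,
$$
with the plus sign for $x<n/2$ and the minus sign otherwise. Averaging over $b$ and using Cauchy–Schwarz gives
$$
\|\theta(x)\|\le A\Big(|\mathcal B|^{-1}\sum_{y\in I}\|\theta(y)\|^2\Big)^{1/2}\le\varepsilon .
$$
Let $\vartheta$ be the lift with values in $[-\varepsilon,\varepsilon]$. The values of $R_b\vartheta$ are integers of modulus at most $A\varepsilon<1$, so they vanish.

Extend $\vartheta$ to all $x\ge0$ by the recurrence $R_{b_1}$. Each $R_b\vartheta$ satisfies this recurrence, which has order at most $M$, and vanishes for $0\le x<n/2$. So it vanishes identically. By Bézout's identity, $E$ kills $\vartheta$. ∎

**Proposition 7.** Let $0<\delta\le\frac12$ and $\delta n\ge\Lambda^{14}$. Take $E$ from Proposition 6 and put $\eta=\Lambda^3(\delta n)^{-1/2}$. Let $\mathbb G$ be a closed group of sequences $I\to\mathbb R/\mathbb Z$ killed by $D$. Let $F\in\mathbb Z[z]$ have degree less than $n$, and let $P=\sum_{x\in I}\rho_xz^x$ with $\delta\le\rho_x\le1-\delta$.

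Suppose that $\langle F-P,\vartheta\rangle=0$ for every $\vartheta:I\to[-\eta,\eta]$ that is killed by $E$ and reduces modulo $1$ to an element of $\mathbb G$. Then there is a $0,1$ polynomial $X$ of degree less than $n$ with $\langle X-F,\theta\rangle=0$ for all $\theta\in\mathbb G$.

*Proof.* Let $X=\sum\xi_xz^x$, where the $\xi_x\in\{0,1\}$ are independent with means $\rho_x$. The probability of the conclusion is
$$
\int_{\mathbb G}f(\theta)\,d\theta,\qquad f(\theta)=\mathbb E\,\mathrm e(\langle X-F,\theta\rangle),
$$
with Haar probability measure. Put $\sigma(\theta)=\sum\rho_x(1-\rho_x)\|\theta(x)\|^2$ and $Y=M^3\log n$. Since
$$
|\mathbb E\,\mathrm e(\xi_xt)|^2=1-4\rho_x(1-\rho_x)\sin^2\pi t,
$$
we have $|f|\le e^{-8\sigma}$. The region $\sigma>Y$ thus contributes at most $e^{-8Y}$ in modulus.

If $\sigma\le Y$, then $\sum\|\theta(x)\|^2\le2Y/\delta$. Proposition 6 applies with $\varepsilon\le\eta\le\Lambda^{-4}$ and gives a lift $\vartheta$. By the hypothesis and Taylor's theorem,
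$$
f(\theta)=\prod_x\mathbb E\,\mathrm e\big((\xi_x-\rho_x)\vartheta(x)\big)=\exp(-2\pi^2\sigma+\gamma),\qquad|\gamma|\le43\eta\sigma\le\frac{43}M .
$$
Here we used $\mathbb E|\xi_x-\rho_x|^3\le\rho_x(1-\rho_x)$. As $M\ge10^6$, we get $\Re f>0$ when $\sigma\le Y$, and $\Re f\ge e^{-21}$ when $\sigma\le1$.

It remains to bound the measure of $\{\sigma\le1\}$ from below. For $x\in I$, the $j$th divided differences of $z^x$ at the roots of $D$ have modulus at most $\binom xj$. By Newton interpolation, the remainder of $z^x$ modulo $D$ has coefficients whose absolute values sum to at most $(2n)^d$. Hence $\sigma\le1$ whenever $\|\theta(x)\|\le(2n)^{-d-1}$ for all $x<d$. Cut $(\mathbb R/\mathbb Z)^d$ into boxes of this side and translate a box of greatest measure. This shows that such $\theta$ have measure at least $(2n)^{-d(d+1)}\ge e^{-Y}$.

The probability is therefore at least $e^{-21-Y}-e^{-8Y}>0$. ∎

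## 4. Isolating a single equation

Fix $k\ge2$. Put $\beta_j=\beta(k-j)$ for $1\le j<k$, and $\beta_j=1$ for all other $j\ge0$.

**Proposition 8.** There is an absolute constant $C_1$ with the following property. Let $M\ge k+1$, and let $\vartheta$ be a real sequence (1) killed by $Z_M$. Suppose that $\vartheta(x)\equiv\alpha x^k\pmod1$ on $\mathbb Z$, and that
$$
j!\,|c_{\zeta,j}|\le M^{-C_1(j+1)}/\beta_j\quad\text{for all }\zeta,j. \tag{2}
$$
Then $\vartheta$ is a real multiple of $x^k$.

*Proof.* Subtract $c_{1,k}x^k$ from $\vartheta$ and $c_{1,k}$ from $\alpha$, so that $c_{1,k}=0$. Suppose that $\vartheta\ne0$. Among the nonzero $c_{\zeta,j}$, with $\zeta$ of order $q$, choose one maximizing $s=q(j+1)$. Then $s\le M$, and $Z_s$ kills $\vartheta$.

Put $G=Z_s/\Phi_q$. For $H\in\mathbb Z[z]$ we have
$$
(HG\vartheta)(x)=\sum_{\zeta\text{ of order }q}j!\,c_{\zeta,j}H(\zeta)G^{[j]}(\zeta)\zeta^{x+j}. \tag{3}
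$$
Let $\mathcal J$ be the ideal of those $H\in\mathbb Z[z]$ for which $HG$, applied to $\alpha x^k$, gives an integer sequence. It contains $(z-1)^{k+1}$. Let $\mathfrak a$ be its image in $\mathbb Z[\zeta_q]$. We claim that
$$
\mathfrak a\ne0,\qquad h(\mathfrak a)\le M^{C(j+1)}\beta_j \tag{4}
$$
for an absolute constant $C$.

Granting this, apply Lemma 4(a),(c) to $G^{[j]}(\zeta_q)\mathfrak a$. We get $H\in\mathcal J$ with
$$
0<|H(\zeta)G^{[j]}(\zeta)|\le\sqrt q\,M^{(C+2)(j+1)}\beta_j
$$
for every $\zeta$ of order $q$. With $C_1=C+4$, the values (3) are integers of modulus less than $1$, so they vanish. The sequences $\zeta^x$ are linearly independent, and this contradicts $c_{\zeta,j}\ne0$.

It remains to prove (4).

**Easy cases.** If $q$ has two distinct prime factors, then $\zeta_q-1$ is a unit and $\mathfrak a=(1)$. If $s>k$ and $q=p^a>1$, then $h(\mathfrak a)\le p^{s/\varphi(q)}\le M^{2(j+1)}$. If $s>k$ and $q=1$, then $j>k$ because $c_{1,k}=0$. So $G$ kills $x^k$, and $\mathfrak a=(1)$.

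From now on assume $s\le k$.

**The denominator of $\alpha$.** Write $\vartheta=\sum_{0\le i<s}x^i\psi_i(x)$. The sequence $\psi_i$ has period
$$
Q_i=\operatorname{lcm}(1,\dots,\lfloor s/(i+1)\rfloor).
$$
Fix a prime $p$, and put $a_i=v_p(Q_i)$ and $f_i=\varphi(p^{a_i})$. Then $\sum_ia_i=\sum_{a\ge1}\lfloor s/p^a\rfloor=v_p(s!)$.

Choose $b>1$ congruent to $1$ modulo the part of $Q_0$ prime to $p$. Require also that $b$ be a primitive root modulo $p^2$ if $p$ is odd, and that $b\equiv5\pmod8$ if $p=2$. Then $b^{f_i}\equiv1\pmod{Q_i}$.

Let $\tau$ be the dilation $(\tau\vartheta)(x)=\vartheta(bx)$. The operator $\tau^{f_i}-b^{if_i}$ annihilates $x^i\psi_i(x)$, so the product of these operators annihilates $\vartheta$. Evaluating at $x=1$ modulo $1$ gives
$$
\alpha\prod_{0\le i<s}(b^{kf_i}-b^{if_i})\in\mathbb Z .
$$
The product is nonzero, so $\alpha$ is rational. Let $N$ be its denominator.

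For odd $p$, the valuation $v_p(b^u-1)$ equals $1+v_p(u)$ if $p-1\mid u$, and is $0$ otherwise. For $p=2$ it equals $2+v_2(u)$. So the $i$th factor has valuation at most
$$
a_i+v_p(k-i)+\mathbf 1_{p-1\mid k-i}+\mathbf 1_{p=2}.
$$
Summing over $i$ gives, for every $p$,
$$
v_p(N)\le v_p(K)+\Big\lceil\frac s{p-1}\Big\rceil,\qquad K=2^s\,s!^2\binom ks. \tag{5}
$$

**The case $q=p^a>1$.** Here $p\le s$. Put $w=v_p(N)$. Every prime power dividing $\binom ks$ is at most $k$, so (5) gives
$$
p^w\le k\,p^{5s/(p-1)}\le k^{11s/p}.
$$
The $t$th differences of $x^k$ are divisible by $t!$, and $p^w\mid(pw)!$. Hence $\mathcal J$ contains $(N/p^w)(z-1)^{pw}$. The ideal $\mathfrak a$ divides $(\zeta_q-1)^{k+1}$, which is coprime to $N/p^w$. Therefore $\mathfrak a$ divides $(\zeta_q-1)^{pw}$, and
$$
h(\mathfrak a)\le p^{pw/\varphi(q)}\le k^{11s/\varphi(q)}\le k^{22(j+1)}.
$$

**The case $q=1$.** Here $s=j+1$. Put
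$$
H=K\beta_j\prod_{p\le s}p^{\lceil s/(p-1)\rceil}.
$$
By Mertens' estimate, $H\le M^{Cs}\beta_j$. It suffices to show that $N$ divides every value of $H\cdot Gx^k$. Primes $p\le s$ are covered by (5).

Let $p>s$ divide $N$. Then $v_p(N)\le v_p(K)+1$, so we need one more factor $p$. Choose $1\le r\le p-1$ with $r\equiv k\pmod{p-1}$. Then $x^k\equiv x^r\pmod p$ for all $x$. Since $Z_s$ kills $\vartheta$, all values of $Z_sx^r$ are divisible by $p$.

If $r\ge s$, then $Z_sx^r$ has degree $r-s<p$ and leading coefficient $s!\,r!/(r-s)!\not\equiv0\pmod p$, which is impossible. So $r\le j$. If $r=j$, then $p\mid\beta_j$. If $r<j$, then $G$ kills $x^r$, so $p$ divides every value of $Gx^k$. This proves (4). ∎

## 5. Proof of Theorem 1

We use Chebyshev's bound $\log\beta_j\ll k$.

**Upper bound.** Put $\Gamma=\max_j\beta_j^{1/(j+1/2)}$ and $D=(z-1)^{k+1}$. For a large absolute constant $C$, every $n\ge n_0:=\lceil k^C\Gamma\rceil$ satisfies
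$$
n\ge\Lambda^{15+2C_1}\Gamma. \tag{6}
$$
Let $S_n=\sum_{x\in I}x^k$, and let $N$ be an integer in $[S_n/4,3S_n/4]$. We apply Proposition 7 with
$$
\delta=\tfrac14,\qquad \mathbb G=\{\alpha x^k\bmod 1:\alpha\in\mathbb R\},\qquad F=Nz,\qquad P=(N/S_n)U .
$$

Let $\vartheta$ be as in its hypothesis. For some $\alpha$, the sequence $\vartheta-\alpha x^k$ is integral on $I$ and killed by $E$. It is therefore integral on $\mathbb Z$, since $E$ is monic with constant term $\pm1$. Lemma 5 gives
$$
j!\,|c_{\zeta,j}|\le64M^2(2M^2/n)^j\eta\le(\Lambda^{12}/n)^{j+1/2}.
$$
Together with (6), this implies (2). Thus $\vartheta$ is a multiple of $x^k$, and $\langle F-P,\vartheta\rangle=0$ as required.

Proposition 7 now gives $\xi_x\in\{0,1\}$ such that $\alpha(\sum\xi_xx^k-N)\in\mathbb Z$ for every real $\alpha$. So $N$ is a sum of distinct $k$th powers.

For $n>2k$ we have $S_{n+1}\le3S_n$. Hence the intervals $[S_n/4,3S_n/4]$ with $n\ge n_0$ cover $[S_{n_0}/4,\infty)$. Thus $T(k)\le n_0^{k+1}$, and
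$$
\log T(k)\le k\log\Gamma+O(k\log k).
$$

**Lower bound.** Fewer than $2^k$ positive integers up to $k^k$ are representable, so $T(k)\ge k^k-2^k+1$.

For $1\le j<k$, Fermat's theorem gives $x^k\equiv x^j\pmod{\beta_j}$. Suppose that $N=\sum_{x\in S}x^k$ and $N\equiv-1\pmod{\beta_j}$. Then
$$
\beta_j-1\le\sum_{x\in S}x^j\le N^{(j+1)/k}.
$$
Hence $T(k)+\beta_j\ge(\beta_j/2)^{k/(j+1)}$. This gives $\log T(k)\ge k\log\beta_j/(j+1)-O(k)$.

**Consequences.** Adleman, Pomerance and Rumely [APR, Proposition 10], improving work of Prachar, proved that for some $c>0$ infinitely many $u$ have at least $u^{c/\log\log u}$ divisors of the form $p-1$. So $\log\beta(u)/\log u$ is unbounded. The divisor bound gives $\log\beta(u)\le u^{o(1)}$. These two facts yield assertion 3.

Replace each such $u$ by an integer in $[1,u]$ at which $\beta$ is largest. We obtain a sequence $u\to\infty$ along which $\log\beta(u)/\log u\to\infty$ and $\beta(u')\le\beta(u)$ for all $u'\le u$. Since $\beta=2$ at odd arguments, these $u$ are eventually even, and $\beta(u+1)=2$. Our two bounds give
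$$
\log T(u+1)\ge\big(\tfrac12-o(1)\big)u\log\beta(u),\qquad \log T(u+2)\le\big(\tfrac25+o(1)\big)u\log\beta(u).
$$
This proves assertion 1.

Finally, suppose $k\le x$ and $T(k)>x^{Bk}$, with $B$ large. Then $k=u+j$ with $j\ge1$ and $\log\beta(u)>\frac12Bj\log x$. The number of such $k$ is at most
$$
\frac2{B\log x}\sum_{u\le x}\log\beta(u)\le\frac{2x}{B\log x}\sum_{p\le x+1}\frac{\log p}{p-1}\ll\frac xB .
$$
This proves assertion 2. ∎

## 6. Residue classes that contain a 0,1 polynomial

**Proposition 9.** Let $D$ be a nonconstant cyclotomic product, $n\ge3$, $0<\delta\le\frac12$ and $L=2\Lambda^{14}$. Suppose that
$$
h_q(D)\le\delta\,(n/L)^{e_q(D)+1}\quad\text{for all }q\ge1. \tag{7}
$$
Let $F\in\mathbb Z[z]$ be congruent modulo $D$, in $\mathbb R[z]$, to a polynomial $P=\sum_{x\in I}\rho_xz^x$ with $\delta\le\rho_x\le1-\delta$. Then $F$ is congruent modulo $D$ to a $0,1$ polynomial of degree less than $n$.

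*Proof.* Taking $q$ large in (7) gives $\delta n\ge L$. Take $E$ from Proposition 6. We first change $F$ by elements of $D\,\mathbb Z[z]$ so that
$$
|(F-P)^{[j]}(\zeta)|\le\frac{M^4\delta n}L\Big(\frac n{2M^2}\Big)^j \tag{8}
$$
whenever $\zeta$ has order $q$ and $j<e_q(DZ_M)$. For $j<e_q(D)$ the left side is already zero.

Pass from $D$ to $DZ_M$ one irreducible factor at a time, adjoining the factors of $z^t-1$ for $t=1,\dots,M$ in turn. Suppose the current product is $D'$ and the next factor is $\Phi_q$, where $q\mid t$. Then
$$
e:=e_q(D')=e_q(D)+t/q-1,\qquad h_q(D')\le h_q(DZ_t)\le h_q(D)M^{2t/q}.
$$
For $H\in\mathbb Z[z]$, subtracting $HD'$ from $F$ preserves the Taylor coefficients already treated. It changes $(F-P)^{[e]}(\zeta)$ by $-H(\zeta)D'^{[e]}(\zeta)$ at each $\zeta$ of order $q$.

Apply Lemma 4(c) to the ideal generated by $D'^{[e]}(\zeta_q)$, obtaining an element $\gamma$. The elements $\gamma\zeta_q^i$, for $0\le i<\varphi(q)$, lie in this ideal and form a real basis of $\mathbb R[z]/(\Phi_q)$. Rounding coordinates in this basis, we can choose $H$ so that the new $F$ satisfies
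$$
|(F-P)^{[e]}(\zeta)|\le q^{3/2}h_q(D')\le M^{2+2t/q}\,\delta\,(n/L)^{e_q(D)+1}.
$$
This implies (8) for $j=e$, because both $M^2$ and $n/L$ are at most $n/(2M^2)$. Induction gives (8) in full.

Now let $\vartheta$ be killed by $E$. Expanding each $g_\zeta$ in binomial coefficients gives
$$
\langle F-P,\vartheta\rangle=\sum_{\zeta,j}(\Delta^jg_\zeta)(0)\,\zeta^j(F-P)^{[j]}(\zeta),
$$
where $\Delta$ is the forward difference. There are at most $M$ terms, and $|(\Delta^jg_\zeta)(0)|\le\max_{[0,n]}|g_\zeta^{(j)}|$. By Lemma 5 and (8),
$$
|\langle F-P,\vartheta\rangle|\le\frac{64M^7\delta}L\|\vartheta\|_1\le\frac\delta2\|\vartheta\|_1 .
$$
By Hahn–Banach, there is a polynomial $W$ of degree less than $n$, with coefficients in $[-\delta/2,\delta/2]$, such that $\langle F-P-W,\vartheta\rangle=0$ for all these $\vartheta$.

Replace $F$ by its remainder modulo $E$. Apply Proposition 7 with $P+W$ and $\delta/2$, taking $\mathbb G$ to be the group of all sequences killed by $D$. The first $d$ values of such a sequence are arbitrary, so the conclusion says that $D\mid X-F$. ∎

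## 7. Proof of Theorem 2

Write $n=2^vn'$ with $n'$ odd. Every $\pm1$ polynomial of length $n$ is congruent modulo $2$ to
$$
U\equiv(z^{n'}-1)^{2^v}/(z-1). \tag{9}
$$

**Upper bound.** Suppose that such a polynomial $F$ is divisible by $(z-1)^m$. Then (9) gives $m\le2^v-1$. If $q=p^a$ is odd and does not divide $n$, then (9) also shows that $F(\zeta_q)\ne0$. Taking norms gives $p^m\le n^{\varphi(q)}$. Hence $m\le\mu(n)$.

Put $\ell=\log n$. By the prime number theorem, some odd prime up to $(1+o(1))\ell$ does not divide $n$. So
$$
\mu(n)\le(1+o(1))\,\ell^2/\log\ell. \tag{10}
$$

**Lower bound.** Put $\varepsilon=C\log\ell/\ell$ and $\lambda=(1-\varepsilon)\ell$, where $C$ is a large constant and $n$ is large in terms of $C$. The implied constants below do not depend on $C$. Let $m$ be the largest integer strictly less than
$$
\min\{2^v/(1+\varepsilon),\ \kappa(n)\lambda\}.
$$
Then $(1-O(\varepsilon))\mu(n)\le m\le\mu(n)$.

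For prime powers $q=p^a>1$, define
$$
y_q=\frac{m\log p}{\lambda\varphi(q)},\qquad e_q=\lfloor y_q\rfloor,\qquad D=(z-1)^m\prod_q\Phi_q^{e_q}.
$$
By (10), $e_q\ge1$ implies $q\ll\ell$. Chebyshev's bound then gives $\deg D\ll m$, so $\log L\ll\log\ell$. We verify (7) with $\delta=\frac12$, using Lemma 4(b).

*Prime powers.* Let $q=p^a>1$. The factor $(z-1)^m$ contributes $\lambda y_q$ to $\log h_q(D)$, and $\Phi_q^{e_q}$ contributes $O(y_q\log\ell)$. Each other power $r>1$ of $p$ with $e_r\ge1$ contributes at most
$$
y_r\frac{\varphi(r)}{\varphi(q)}\log p=y_q\log p .
$$
There are $O(\log\ell/\log p)$ such $r$. Hence $\log h_q(D)\le(e_q+1)(\lambda+O(\log\ell))$, which suffices if $C$ is large.

*The case $q=1$.* Here $e_1(D)=m$, and
$$
\log h_1(D)\le\frac m\lambda\sum_{p^a\ll\ell}\frac{\log^2p}{\varphi(p^a)}=o(m).
$$

*Other $q$.* We have $h_q(D)=1$ unless $q$ has exactly two prime factors $p_1,p_2$. In that case
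$$
\log h_q(D)\le\frac{2m\log p_1\log p_2}{\lambda\varphi(q)}\le\frac{2m}\lambda=o(\ell).
$$

Thus (7) holds. Next we show that $D$ divides $U$ modulo $2$. If $q$ is an odd prime power with $e_q\ge1$, then $\varphi(q)/\log p\le m/\lambda<\kappa(n)$, so $q\mid n$. Also $e_q\le m<2^v$. The multiplicity of $z-1$ in $D$ modulo $2$ is
$$
m+\sum_{a\ge1}\varphi(2^a)e_{2^a}\le m\big(1+O(\log\ell/\ell)\big)\le m(1+\varepsilon)<2^v .
$$
Comparison with (9) proves the divisibility.

We may therefore write $U=DH+2F$ with $F,H\in\mathbb Z[z]$. Then $F\equiv U/2\pmod D$, and Proposition 9 gives a $0,1$ polynomial $X\equiv F\pmod D$ of degree less than $n$. The polynomial $U-2X$ has $n$ coefficients $\pm1$ and is divisible by $D$. Hence $m^*(n)\ge m$.

**Consequences.** Take $n=2^w\operatorname{lcm}(1,\dots,y)$ with $y^2\le2^w<2y^2$. Then $\log n\sim y$ and $\kappa(n)\ge(1-o(1))y/\log y$. So $m^*(n)\ge(1-o(1))y^2/\log y$. With (10), this gives the maximal order of $m^*$, and inversion gives the formula for $N^*$. Finally, $\kappa(2^a)=2/\log3$. ∎

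## 8. Proof of Theorem 3

**Lower bound.** Let $X$ be a $0,1$ polynomial of degree $n-1$ divisible by $(z+1)^m$. We may assume $n<2^{m+1}$. Then $X(1)=2^m$, and so $z^2+1\nmid X$. Hence
$$
2^{m/2}\le|X(i)|\le|U(i)|+(n-2^m)\le\sqrt2+n-2^m .
$$

**Upper bound.** Let $C$ be a large constant and let $m$ be large. Put
$$
F=(z+1)^m\Phi_6\Phi_{10},\quad D=(z-1)F,\quad K=\lfloor m^C2^{m/2}\rfloor,\quad n=2^m+K,\quad\delta=\frac K{2n}.
$$
Then $L=m^{O(1)}$. Lemma 4(b) gives $h_q(D)\ll2^{m/2}$ except when $q\in\{1,6,10\}$. For those $q$ we have $h_q(D)\ll2^m$ and $e_q(D)=1$. So (7) holds.

Let $P_0=(1-2\delta)U$, so that $P_0(1)=2^m=F(1)$. If $D$ kills $\vartheta$, then $g_1$ is constant and $F$ kills the other terms of (1). Partial summation and Lemma 5 give
$$
|\langle F-P_0,\vartheta\rangle|\le\sum_{\zeta\ne1}\Big|\sum_{x\in I}g_\zeta(x)\zeta^x\Big|\ll\frac{M^4}n\|\vartheta\|_1 .
$$
This is at most $\delta\|\vartheta\|_1$. By Hahn–Banach, $F$ is congruent modulo $D$ to a real polynomial of length $n$ with coefficients in $[1-3\delta,1-\delta]$.

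Proposition 9 gives a $0,1$ polynomial $X\equiv F\pmod D$ of degree less than $n$. It is divisible by $(z+1)^m$, and it is nonzero because $X(1)=2^m$. ∎
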